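# Equivariant nonabelian Poincaré duality and the stable homology of Hilbert schemes of points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, in degrees below $d$, the integral homology of the Hilbert scheme of $d$ points on a smooth complex variety $X$ of any dimension $n\ge 2$. It is the homology of a space of maps from $X$ to a connective cover of $BU$. In particular it stabilizes as $d$ grows, and Göttsche's formula for the stable Betti numbers of surfaces holds in every dimension. The proof treats the Hilbert scheme as factorization homology and applies nonabelian Poincaré duality. Its local input is that the Hilbert scheme of $\mathbb A^n$ approximates $BU$ in a range independent of $n$. Working equivariantly for complex conjugation, we obtain the corresponding results for real points.

## 1 Introduction

This paper concerns the topology of $\mathrm{Hilb}_d(X)$, the scheme parametrizing subschemes of length $d$ in a smooth variety $X$. When $X$ is a surface, this scheme is smooth [Fo]. Its Betti numbers were computed by Ellingsrud–Strømme [ES] for the plane and by Göttsche [Gö] for projective surfaces. Their formulas show that each Betti number is eventually independent of $d$.

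In dimension $n\ge3$ the situation is very different. The Hilbert scheme is still connected [Ha], and the method of Horrocks [Ho] controls its algebraic fundamental group. But it is reducible for large $d$ [Ia], and for large $n$ it has arbitrarily bad singularities, up to retraction [Je]. The known calculations concern small $d$ or large $n$. Hoyois–Jelisiejew–Nardin–Totaro–Yakerson [HJNTY] showed that $\mathrm{Hilb}_d(\mathbb A^n)$ has the cohomology of $BU(d-1)$ in degrees at most $2n-2d+2$. Graffeo–Monavari–Moschetti–Ricolfi [GMMR] computed its class in the Grothendieck ring for $d\le8$, and in the limit $n\to\infty$. These results say nothing when $X$ is fixed and $d$ grows. To our knowledge, it has been open whether the homology stabilizes even for $X=\mathbb A^3$.

We settle this problem using the approach of Horev–Klang–Zou [HKZ]. They compute an invariant of a $G$-manifold by writing it as equivariant factorization homology, recognizing its coefficients as a loop space, and applying equivariant nonabelian Poincaré duality to obtain a mapping space. The nonequivariant duality is due to Salvatore [Sa], Lurie [HA] and Ayala–Francis [AF]. For us, $G$ acts by complex conjugation and the coefficients are the Hilbert schemes of affine space. Our first theorem identifies them in a range.

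Call a map *homologically $m$-connected* if its relative integral homology vanishes in degrees $\le m$.

**Theorem 1.** (Theorem 4.0.1) *Let $n\ge2$ and $c=\lfloor d/2\rfloor$. The tautological bundle defines maps*
$$\mathrm{Hilb}_d(\mathbb A^n)(\mathbb C)\to BU,\qquad \mathrm{Hilb}_d(\mathbb A^n)(\mathbb R)\to BO .$$
*The first is $(2c+1)$-connected, and the second is homologically $c$-connected.*

The coefficients thus approximate the infinite loop space of Atiyah's connective Real K-theory $k\mathbb R$. Duality for these coefficients leads to the main result. Below, $M^+$ is the one-point compactification of $M$, and $BU\langle 2n\rangle$ is the $(2n-1)$-connected cover of $BU$.

**Theorem 2.** (Theorem 5.0.1) *Let $X$ be a smooth, geometrically connected, quasi-projective variety of dimension $n\ge2$, and let $M=X(\mathbb C)$.*

1. *If $X$ is a complex variety, there is a homologically $d$-connected map*
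$$\mathrm{Hilb}_d(X)(\mathbb C)\longrightarrow \mathrm{Map}_*(M^+,BU\langle 2n\rangle)_d\simeq\Omega^\infty_d(ku\wedge M_+).$$
2. *If $X$ is a real variety and $X(\mathbb R)$ has $s\geq 0$ components, there is a homologically $\lfloor (d+1-s)/2\rfloor$-connected map*
$$\mathrm{Hilb}_d(X)(\mathbb R)\longrightarrow \mathrm{Map}^{C_2}_*(M^+,\Omega^\infty\Sigma^{n\rho}k\mathbb R)_d .$$

*The subscript $d$ selects the components of degree $d$, and $\rho$ is the regular representation of $C_2$.*

**Corollary 3.** (Corollary 6.1.1) *For complex $X$, the group $H_i(\mathrm{Hilb}_d(X)(\mathbb C);\mathbb Z)$ is independent of $d>i$. Its rank is the coefficient of $t^i$ in*
$$\prod_{\substack{j,k\ge0\\ (j,k)\ne(0,0)}}\bigl(1-(-t)^{j+2k}\bigr)^{(-1)^{j+1}b_j(M)} .$$

The range in Theorem 2(1) cannot be improved in general, as $X=\mathbb A^2$ shows. We do not know the optimal range for a fixed $n\ge3$.

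Several ideas in the proofs have earlier sources.

- The cancellation between endomorphisms and automorphisms in Section 4.1 goes back to the count of commuting matrices by Feit–Fine [FF]. For $n=2$, our strata are unions of the cells of [ES].
- The contraction of a space of generators in Section 4.3 follows [HJNTY].
- The description of $ku\wedge M_+$ by points labelled with vector spaces is Segal's [Se].
- The passage from local to global stability is in the tradition of McDuff [McD] and Kupers–Miller [KM]. We carry it out by filtering the coefficients by their homology groups, as Angelini-Knoll–Salch [AKS] do for commutative ring spectra.

**Structure of the paper.** Section 2 expresses the Hilbert scheme as equivariant factorization homology. Section 3 proves the form of duality that we need and constructs the comparison map. Section 4 treats affine space, and Section 5 treats an arbitrary smooth variety. Section 6 contains computations. Appendix A proves an estimate for symmetric powers.

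**Foundations.** Colimits of spaces and of chain complexes are homotopy colimits, formed in $\infty$-categories [HTT, HA]. The analytification of the Hilbert scheme of points is the Douady space, so holomorphic charts induce homeomorphisms between spaces of finite subschemes. Compactly supported cohomology means sheaf cohomology of locally compact spaces.

**Notation.** Throughout, $\Bbbk$ is $\mathbb R$ or $\mathbb C$, $G=\mathrm{Gal}(\mathbb C/\Bbbk)$, and $\kappa=\dim_{\mathbb R}\Bbbk=2/|G|$. The $\Bbbk$-variety $X$ is as in Theorem 2, and $M=X(\mathbb C)$ is a $G$-manifold. If $G$ is trivial, $k\mathbb R$ means $ku$. We write $\mathbb F$ for a field. The grading by length or degree of a zero-cycle is called *weight*. A chain complex *lies in degrees $\ge a$* if its homology vanishes in degrees $<a$.

## 2 Hilbert schemes as equivariant factorization homology

In Section 2.1 we set up a version of equivariant factorization homology that uses only holomorphic balls. In Section 2.2 we apply it to Hilbert schemes.

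### 2.1 Disjoint unions of balls

Let $\mathbb B\subset\mathbb C^n$ be the open unit ball, with $G$ acting by conjugation.

**Definition 2.1.1.** A *ball* in $M$ is a subset $\phi(\mathbb B)$, where $\phi$ is a holomorphic open embedding of a neighbourhood of $\overline{\mathbb B}$. We require either that $\phi$ be equivariant, or that $\phi(\overline{\mathbb B})$ be disjoint from its conjugate.

Let $\mathcal D$ be the set of $G$-invariant finite unions of balls with disjoint closures. Order it by setting $U\le U'$ if $U=U'$ or $\overline U\subset U'$. For a functor $F$ on $\mathcal D$, put
$$\int_MF=\operatorname*{colim}_{U\in\mathcal D}F(U).$$
We call $F$ *locally constant* if it inverts those inclusions $U\le U'$ that are bijective on $\pi_0$.

This colimit plays the role of the $G$-fixed points of the equivariant factorization homology of [HKZ, Section 3]. We will only use the definition just given.

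Every $U\in\mathcal D$ can be slightly shrunk or thickened by changing radii. The map $U\to\pi_0U$ is a $G$-homotopy equivalence. For a finite invariant subset $S\subset M$, let $\mathcal D_S=\{U\in\mathcal D: S\subset U\}$. This poset is cofiltered, because it contains the unions of sufficiently small balls around the points of $S$.

**Lemma 2.1.2.** *Suppose that each point $y$ of a space $Y$ is assigned a finite invariant subset $\operatorname{supp}(y)\subset M$, and that $Y_U=\{y:\operatorname{supp}(y)\subset U\}$ is open for all $U\in\mathcal D$. Then $\int_MY_U\simeq Y$.*

*Proof.* By [HA, Theorem A.3.1], a space is the colimit of a diagram of open subsets if, for each point, the indices whose subsets contain that point form a weakly contractible category. Here that category is $\mathcal D_{\operatorname{supp}(y)}$. ∎

**Lemma 2.1.3.** *If $F$ is locally constant and $S\subset M$ is finite and invariant, then $\operatorname{colim}_{\mathcal D_S}F\to\int_MF$ is an equivalence.*

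*Proof.* Let $\mathcal D'\supset\mathcal D_S$ consist of those $U$ whose boundary misses $S$.

First, $\mathcal D_S$ is cofinal in $\mathcal D'$. For $U\in\mathcal D'\setminus\mathcal D_S$, the elements of $\mathcal D_S$ above $U$ are the elements of $\mathcal D$ containing the compact set $\overline U\cup S$. They form a cofiltered poset, since thickenings of $U$ together with small balls around $S\setminus U$ give a neighbourhood basis of that set.

Second, $F$ is left Kan extended from $\mathcal D'$. For $U\notin\mathcal D'$, the elements of $\mathcal D'$ below $U$ form a directed poset, in which the slight shrinkings of $U$ are cofinal. The functor $F$ takes the inclusion of each such shrinking into $U$ to an equivalence. ∎

### 2.2 The Hilbert scheme of a ball

For an invariant open set $U\subset M$, let $\mathcal H_d(U)\subset\mathrm{Hilb}_d(X)(\Bbbk)$ be the open subspace of subschemes supported in $U$. Put $\mathcal H(U)=\coprod_d\mathcal H_d(U)$. The functor $\mathcal H$ takes disjoint unions to products, and Lemma 2.1.2 gives
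$$\int_M\mathcal H_d\simeq \mathrm{Hilb}_d(X)(\Bbbk).\tag{2.2.1}$$

Let $P_d\subset\mathrm{Hilb}_d(\mathbb A^n)(\Bbbk)$ be the compact subspace of subschemes supported at the origin. The following is a theorem of Totaro [To] for complex affine space.

**Lemma 2.2.2.** *Let $D$ be $\mathbb C^n$ or an invariant ball, and let $x\in D^G$. The inclusion into $\mathcal H_d(D)$ of the subschemes supported at $x$, which form a copy of $P_d$, is a weak equivalence.*

*Proof.* We may assume that $D\subset\mathbb C^n$ is centred at the origin. Translation along a line segment reduces us to $x=0$.

Let $f(Z)$ be the largest norm of a point in the support of $Z$. This function is continuous and proper, because the Hilbert–Chow morphism is proper. So the sets $\{f<r\}$ form a neighbourhood basis of $P_d$. By scaling, all inclusions among them are homotopy equivalences. Since the pair is semialgebraic, it can be triangulated, and so $P_d$ also has a basis of neighbourhoods that deformation retract onto it. Interleaving the two bases proves the claim for finite $r$. The case $r=\infty$ follows by taking the union. ∎

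If $D$ is a ball disjoint from its conjugate $D'$, then $\mathcal H_{2a}(D\sqcup D')$ is the space of complex subschemes of length $a$ in $D$. The lemma applies to this space with $\Bbbk=\mathbb C$. It follows that $\mathcal H$ is locally constant on $\mathcal D$.

## 3 Equivariant nonabelian Poincaré duality for K-theory

For a $G$-space $Y$, put $\mathcal K(Y)=\Omega^\infty(k\mathbb R\wedge Y_+)^G$. Let $\mathcal K_d(Y)$ be the part lying over $d\in\mathbb Z=\pi_0\mathcal K(*)$. The goal of this section is the following theorem, in which $\mathbb C^n$ is regarded as a representation of $G$.

**Theorem 3.0.1.** *There are equivalences*
$$\int_M\mathcal K\simeq\mathcal K(M)\simeq\mathrm{Map}^G_*(M^+,\Omega^\infty\Sigma^{\mathbb C^n}k\mathbb R).$$

For framed $G$-manifolds, this is an instance of the duality theorems of [HKZ, Section 4]. Our $M$ is usually not framed, and a Thom isomorphism takes the place of the framing. We first use the theorem to construct the comparison map.

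### 3.1 The comparison map

For a finite $G$-set $S$, the space $\mathcal K(S)$ is the group completion of the classifying space of Real vector bundles on $S$. Its functoriality in $S$ is given by direct image. Each free orbit contributes a factor $\mathbb Z\times BU$. When $G=C_2$, each fixed point contributes a factor $\mathbb Z\times BO$.

**Construction 3.1.1.** For $U\in\mathcal D$ and $Z\in\mathcal H(U)$, the complex vector spaces $\mathcal O(Z\cap D)$, for $D\in\pi_0U$, form a Real vector bundle on $\pi_0U$. These bundles vary continuously with $Z$. For $U\le U'$, the bundle on $\pi_0U'$ is canonically the direct image of the one on $\pi_0U$. We obtain a natural transformation
$$\mathcal H(U)\to\mathcal K(\pi_0U)\simeq\mathcal K(U).$$
By (2.2.1) and Theorem 3.0.1, it induces a map
$$\theta_d\colon \mathrm{Hilb}_d(X)(\Bbbk)\longrightarrow\mathcal K_d(M).$$

### 3.2 A Künneth formula

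A functor $\Phi$ from finite $G$-sets to spaces or to chain complexes has a unique extension to $G$-spaces that preserves sifted colimits [HTT, 5.5.8.15]. We denote the extension by $\Phi$ as well. It is the left Kan extension, so $\Phi(Y)$ is the coend of $\mathrm{Map}_G(S,Y)\otimes\Phi(S)$ over finite $G$-sets $S$. For $U\in\mathcal D$ we have $\Phi(U)\simeq\Phi(\pi_0U)$.

**Proposition 3.2.1.**

1. *If $\Phi$ takes values in spaces, then $\int_M\Phi\simeq\Phi(M)$.*
2. *Suppose that $\Phi$ takes values in chain complexes over $\mathbb F$, and that $F$ is a locally constant functor from $\mathcal D$ to such complexes. Then the natural map*
$$\int_M(\Phi\otimes F)\longrightarrow\Phi(M)\otimes\int_MF$$
*is an equivalence.*

*Proof.* By the coend formula, it suffices to treat $\Phi=\mathrm{Map}_G(S,-)$ in (1), and its chains in (2). Put $Y=\mathrm{Map}_G(S,M)$, and define the support of a map to be its image. Then $Y_U=\mathrm{Map}_G(S,U)$, and (1) follows from Lemma 2.1.2.

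For (2), note that $Y$ is a manifold. Let $\omega$ be its dualizing complex and $j_U\colon Y_U\to Y$ the inclusion. Then $C_*(Y_U)\simeq R\Gamma_c(Y,j_{U!}j_U^*\omega)$. Since $R\Gamma_c$ preserves colimits, the map in (2) is obtained by applying $R\Gamma_c$ to
$$\operatorname*{colim}_U\bigl(j_{U!}j_U^*\omega\otimes F(U)\bigr)\longrightarrow\omega\otimes\int_MF .$$
At $y\in Y$, the stalk of the source is $\omega_y\otimes\operatorname{colim}_{\mathcal D_{\operatorname{supp}(y)}}F$. By Lemma 2.1.3, the map is an equivalence on every stalk. ∎

### 3.3 Proof of Theorem 3.0.1

The spectrum $(k\mathbb R\wedge Y_+)^G$ is connective for every $G$-space $Y$, since $ku$ and $ko$ are connective. The functor $\Omega^\infty$ preserves sifted colimits of connective spectra [HA, 1.4.3.9]. Hence $\mathcal K$ is the extension of its restriction to finite $G$-sets, and Proposition 3.2.1(1) gives the first equivalence.

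As $X$ is a variety, $M$ is the interior of a compact $G$-manifold with boundary. By Atiyah duality [LMS, III.5], the dual of $M_+$ is the Thom spectrum of $-TM$ relative to that boundary. The tangent bundle is a Real vector bundle of rank $n$, and $k\mathbb R$ is Real oriented. The Thom isomorphism therefore gives $k\mathbb R\wedge M_+\simeq F(M^+,\Sigma^{\mathbb C^n}k\mathbb R)$. Taking fixed points and applying $\Omega^\infty$ gives the second equivalence. ∎

## 4 The Hilbert scheme of affine space

The tautological bundle on $\mathrm{Hilb}_d(\mathbb A^n)(\Bbbk)$ has fibre $\mathcal O(Z)$ at $Z$. Let $\chi$ be its stable classifying map to $BGL(\Bbbk)$.

**Theorem 4.0.1.** *The relative integral homology of $\chi$ vanishes in degrees less than $\kappa(\lfloor d/2\rfloor+1)$. For $\Bbbk=\mathbb C$, so do its relative homotopy groups.*

By Lemma 2.2.2, we may work with $P_d$. In Section 4.1 we show that its low-degree homology is carried by subschemes that meet a fixed line in large length. We deduce stability in Section 4.2 and identify the limit in Section 4.3.

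Write
$$R=\Bbbk[x_1,\dots,x_{n-1}],\qquad \mathfrak m=(x_1,\dots,x_{n-1})\subset R,\qquad A=R[z],\qquad \mathfrak n=(\mathfrak m,z)\subset A .$$
For a finitely generated $A$-module $N$, let $Q_c(N)$ be the space of submodules $K\subset N$ such that $N/K$ has dimension $c$ and is supported at the origin. Every such $K$ contains $\mathfrak n^cN$. Thus $Q_c(N)=Q_c(N/\mathfrak n^cN)$ is a closed algebraic subset of a Grassmannian. In particular, $P_d=Q_d(A)$.

### 4.1 A vanishing theorem

For $I\in P_d$, put $W=A/I$. Then $W/\mathfrak mW=\Bbbk[z]/z^h$ for some $h$, which is upper semicontinuous in $I$. Let $P_{d,h}\subset P_d$ be the locally closed subset on which it has a given value.

**Proposition 4.1.1.** *For every local system $\mathcal L$ of abelian groups, $H^i_c(P_{d,h};\mathcal L)=0$ for $i<\kappa(d-h)$.*

*Proof.* We forget the action of $z$ on $W$, and show that the fibres of the resulting map have the compactly supported cohomology of $\Bbbk^{d-h}$.

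Call a $d$-dimensional $R$-module $W$ *framed* if $\mathfrak m$ acts nilpotently and we are given a linear isomorphism $W/\mathfrak mW\cong\Bbbk[z]/z^h$. Each point of $P_{d,h}$ defines a framed module. By Nakayama's lemma, any $R$-linear map between framed modules that respects the framings is an isomorphism. So the isomorphisms between two framed modules are the solutions of a system of inhomogeneous linear equations. In particular, two real framed modules that become isomorphic over $\mathbb C$ are already isomorphic over $\mathbb R$.

*Step 1: one isomorphism class.* Let $Y\subset P_{d,h}$ be the set of ideals whose framed module is isomorphic to a given $W_0$, and assume that $Y$ is nonempty. Put $\mathfrak u=\mathrm{Hom}_R(W_0,\mathfrak mW_0)$. Let $\widetilde Y$ be the space of pairs consisting of $I\in Y$ and a framed isomorphism $A/I\to W_0$.

The linear system defining these isomorphisms varies continuously with $I$, and its solution space always has dimension $\dim\mathfrak u$. Hence $\pi\colon\widetilde Y\to Y$ is a locally trivial bundle of affine spaces of dimension $\dim\mathfrak u$.

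On the other hand, transporting $z$ and $1$ to $W_0$ identifies $\widetilde Y$ with the space of pairs $(T,v)$ such that

- $T\in\mathrm{End}_R(W_0)$ induces multiplication by $z$ on $W_0/\mathfrak mW_0$, and
- $v\in W_0$ reduces to $1$.

Indeed, any such $T$ is nilpotent, and any such $v$ generates $W_0$ over $R[T]$ by Nakayama's lemma. We recover $I$ as the annihilator of $v$. These pairs form an affine space over $\mathfrak u\oplus\mathfrak mW_0$, of dimension $\dim\mathfrak u+d-h$.

Let $o$ be the orientation system of the fibres of $\pi$. Then
$$H^i_c(Y;\mathcal L)\cong H_c^{\,i+\kappa\dim\mathfrak u}\bigl(\widetilde Y;\pi^*(\mathcal L\otimes o)\bigr).$$
As $\widetilde Y$ is a Euclidean space, this group vanishes unless $i=\kappa(d-h)$.

*Step 2: all isomorphism classes.* Put $V'=\mathbb C^{d-h}$ and $V=V'\oplus\mathbb C[z]/z^h$. Let $\mathcal M$ be the variety of tuples of $n-1$ commuting nilpotent endomorphisms of $V$ whose images span $V'$. Let $\Gamma\subset GL(V)$ be the connected group of elements that preserve $V'$ and act trivially on $V/V'$. The $\Gamma$-orbits in $\mathcal M$ are the isomorphism classes of complex framed modules.

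Rosenlicht's theorem [Ro] says that a variety with an algebraic group action has a dense invariant open subset admitting a geometric quotient. By Noetherian induction, $\mathcal M$ has a finite filtration by closed invariant subsets, whose successive differences $\mathcal M_\alpha$ admit morphisms $\mathcal M_\alpha\to\mathcal M_\alpha/\Gamma$ with the orbits as fibres.

Over $P_{d,h}$, the spaces $\mathfrak mW$ form a subbundle of the tautological bundle. Choosing adapted frames gives, locally on $P_{d,h}$, continuous maps to $\mathcal M$ that are well defined up to $\Gamma$. So $P_{d,h}$ inherits a finite closed filtration, with differences $P_\alpha$ and continuous maps $f_\alpha\colon P_\alpha\to\mathcal M_\alpha/\Gamma$.

The nonempty fibres of $f_\alpha$ are the sets $Y$ of Step 1. By proper base change, $R^if_{\alpha!}\mathcal L=0$ for $i<\kappa(d-h)$. The Leray spectral sequence gives the same vanishing for $H^i_c(P_\alpha;\mathcal L)$. The long exact sequences of the filtration finish the proof. ∎

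For a monic polynomial $g\in\Bbbk[z]$, let $L_g=(\mathfrak m,g)\subset A$.

**Corollary 4.1.2.** *For $0\le c\le d$, the relative integral homology of $Q_c(L_{z^{d-c}})\subset P_d$ vanishes in degrees less than $\kappa(c+1)$. The space $P_d$ is connected, and it is simply connected if $\Bbbk=\mathbb C$.*

*Proof.* The complement of this closed subset is the union of the $P_{d,h}$ with $d-h\ge c+1$. The pair is compact and triangulable. By Proposition 4.1.1, its cohomology with any local coefficients vanishes below degree $\kappa(c+1)$. The first claim follows by universal coefficients.

For $c=0$ the subspace is a point, so $P_d$ is connected. If $\kappa=2$, then also $H^1(P_d,*;\mathbb Z[\pi_1])=0$. This group consists of the crossed homomorphisms $\pi_1\to\mathbb Z[\pi_1]$, one of which is $\gamma\mapsto\gamma-1$. Hence $\pi_1$ is trivial. ∎

### 4.2 Adding points

For $U\in\mathcal D$, Lemma 2.2.2 and Corollary 4.1.2 identify $\pi_0\mathcal H(U)$ with $\mathbb N[\pi_0U]^G$, the monoid of invariant effective zero-cycles on $\pi_0U$.

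**Lemma 4.2.1.** *This monoid acts on $H_*(\mathcal H(U))$, with any coefficients and naturally in $U$. The action is characterized as follows. If $\xi$ is a cycle of subschemes supported in a finite invariant set $S$, and $Z\in\mathcal H(U\setminus S)$, then $[Z]\cdot[\xi]=[Z\sqcup\xi]$.*

*Proof.* By Lemma 2.2.2, every homology class has a representative of this form.

We claim that $\pi_0\mathcal H(U\setminus S)\to\pi_0\mathcal H(U)$ is bijective. Surjectivity is clear. Since the punctual Hilbert schemes are connected, any $Z$ can be deformed near its support to a reduced subscheme. Likewise, a conjugate pair of points near a real point can be deformed to two real points. Since $n\ge2$, removing a finite set disconnects neither a ball, nor the real locus of an invariant ball, nor the complement of that locus. So we can move the points one at a time, which proves injectivity.

Thus $[Z\sqcup\xi]$ depends on $Z$ only through $[Z]$. A chain bounding the difference of two representatives $\xi$ and $\xi'$ involves only subschemes supported in a compact subset of $U$. Choosing $Z$ outside that subset shows that $[Z\sqcup\xi]=[Z\sqcup\xi']$. The axioms for an action, and naturality, follow from the formula. ∎

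For one invariant ball we obtain an operator $\sigma\colon H_*(P_d)\to H_*(P_{d+1})$, which adds a point.

**Proposition 4.2.2.** *Let $m=\kappa(\lfloor d/2\rfloor+1)$. With any coefficients, $\sigma\colon H_i(P_d)\to H_i(P_{d+1})$ is bijective for $i<m-1$ and surjective for $i=m-1$.*

*Proof.* Put $c=\lfloor d/2\rfloor$ and $h=d-c\ge c$. The case $c=0$ is contained in Corollary 4.1.2, so assume $c\geq1$. Let $E$ be the $A/\mathfrak n^c$-module with generators $e_1,\dots,e_{n-1},\epsilon$ and relations
$$x_ie_j=x_je_i,\qquad x_i\epsilon=0 .$$

Let $g$ be monic and divisible by $z^c$. The generators $x_1,\dots,x_{n-1},g$ of $L_g$ form a regular sequence, so their relations are the Koszul relations. Since $g\in\mathfrak n^c$, there is a surjection
$$\pi_g\colon L_g\to E,\qquad x_i\mapsto e_i,\quad g\mapsto\epsilon,$$
with kernel $\mathfrak n^cL_g$. Define
$$j_g\colon Q_c(E)\to\mathrm{Hilb}_{c+\deg g}(\mathbb A^n)(\Bbbk),\qquad K\mapsto\pi_g^{-1}(K).$$
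The quotient $A/j_g(K)$ is an extension of $\Bbbk[z]/g$ by $E/K$. These quotients form a flat family over the space of pairs $(g,K)$, so $j_g(K)$ is continuous in both variables.

The map $j_{z^h}$ identifies $Q_c(E)$ with $Q_c(L_{z^h})\subset P_d$. Likewise, $j_{z^{h+1}}$ identifies it with $Q_c(L_{z^{h+1}})\subset P_{d+1}$. By Corollary 4.1.2, both maps are bijective on $H_i$ for $i<m-1$ and surjective for $i=m-1$. It remains to show that $(j_{z^{h+1}})_*=\sigma\circ(j_{z^h})_*$.

The polynomials $z^h(z+t)$, for $t\in[0,1]$, give a homotopy from $j_{z^{h+1}}$ to $j_g$, where $g=z^h(z+1)$. Let $\alpha$ be the automorphism of $E$ that fixes each $e_i$ and multiplies $\epsilon$ by $1+z$. The restriction of $\pi_{z^h}$ to $L_g$ is $\alpha\pi_g$, and so
$$j_g(K)=j_{z^h}(\alpha K)\cap(\mathfrak m,z+1).$$
Thus $j_g$ is $j_{z^h}\circ\alpha$ followed by the addition of a disjoint point. Finally, the units $1+tz$ join $\alpha$ to the identity. ∎

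### 4.3 Comparison with Quot schemes

Projection onto the first $r$ summands of $A^{r+1}$ defines inclusions
$$P_d=Q_d(A)\subset Q_d(A^2)\subset Q_d(A^3)\subset\cdots .$$
They are compatible with the tautological quotient bundles.

**Lemma 4.3.1.** *The tautological bundles induce an equivalence $\operatorname{colim}_rQ_d(A^r)\simeq BGL_d(\Bbbk)$.*

*Proof.* A point of the frame bundle over $Q_d(A^r)$ consists of $n$ commuting nilpotent endomorphisms of $\Bbbk^d$, together with $r$ vectors generating the resulting module. The inclusion of this space into the frame bundle over $Q_d(A^{r+d})$ is nullhomotopic. To see this, first move the last $d$ vectors linearly from zero to the standard basis. Then scale the endomorphisms and the first $r$ vectors to zero. So the colimit of the frame bundles is contractible. ∎

The next lemma embeds these Quot schemes in Hilbert schemes of more points. It fails for $n=1$.

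**Lemma 4.3.2.** *For all $d,r\ge1$, there are an integer $e\geq 0$ and a map $\psi\colon Q_d(A^r)\to P_{d+e}$ with the following properties.*

1. *The map $\psi$ respects the tautological bundles up to a trivial summand.*
2. *Its restriction to $P_d$ induces $\sigma^e$ on homology.*

*Proof.* Put $\mathfrak a=(x_1^d,\dots,x_{n-1}^d,z^d)$, $J=\mathfrak a^{r-1}$ and $e=\dim A/J$. The $A/\mathfrak a$-module $J/\mathfrak aJ$ is free on the monomials of degree $r-1$ in the $n$ generators of $\mathfrak a$. Since $n\ge2$, there are at least $r$ such monomials. Taking the coefficients of $r$ of them, the first being $z^{d(r-1)}$, gives a surjection $J\to(A/\mathfrak a)^r$.

For $K\in Q_d(A^r)$, the ideal $\mathfrak a\subset\mathfrak n^d$ kills $A^r/K$. We may therefore set
$$\psi(K)=\ker\bigl(J\to(A/\mathfrak a)^r\to A^r/K\bigr).$$
The exact sequence $0\to A^r/K\to A/\psi(K)\to A/J\to0$ proves (1).

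For (2), put $\bar A=A/(x_1^d,\dots,x_{n-1}^d)$. The image of $J$ in $\bar A$ is the free module $z^{d(r-1)}\bar A$. Division by $z^{d(r-1)}$ gives an $A$-linear surjection $J\to\bar A$, which reduces modulo $z^d$ to the first coefficient above.

For $I\in P_d$, let $I_t$ be its translate by $t$ along the $z$-axis. Then $A/I_t$ is a quotient of $\bar A$. The ideals
$$\psi_t(I)=\ker\bigl(J\to\bar A\to A/I_t\bigr),\qquad t\in[0,1],$$
define a flat family, hence a homotopy of maps to $\mathrm{Hilb}_{d+e}(\mathbb A^n)(\Bbbk)$. At $t=0$ we obtain $\psi(I)$. At $t=1$, the element $z$ is invertible in $A/I_1$, so $\psi_1(I)=J\cap I_1$. Thus $\psi_1$ translates a subscheme and adds a fixed disjoint subscheme of length $e$. By Lemma 4.2.1, it induces $\sigma^e$. ∎

### 4.4 Proof of Theorem 4.0.1

Adding a point adds a trivial line to the tautological bundle. So $\chi$ induces a map
$$\operatorname*{colim}_\sigma H_*(P_d)\longrightarrow H_*(BGL(\Bbbk)).\tag{4.4.1}$$
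We claim that it is an isomorphism, with any coefficients.

A class in the target comes from some $BGL_d(\Bbbk)$, and hence from some $Q_d(A^r)$ by Lemma 4.3.1. By Lemma 4.3.2(1), it comes from $P_{d+e}$.

Now suppose that $\xi\in H_*(P_d)$ maps to zero. After applying a power of $\sigma$, we may assume that it maps to zero in $H_*(BGL_d(\Bbbk))$. By Lemma 4.3.1, it vanishes in some $H_*(Q_d(A^r))$. Lemma 4.3.2(2) then gives $\sigma^e\xi=0$. This proves the claim.

The statement about homology now follows from Proposition 4.2.2. For $\Bbbk=\mathbb C$, both spaces are simply connected by Corollary 4.1.2, and the relative Hurewicz theorem gives the statement about homotopy. ∎

## 5 The Hilbert scheme of a smooth variety

For $d\in\mathbb Z$, put
$$\nu(d)=\begin{cases}d+1&\text{if }\Bbbk=\mathbb C,\\ (d+2-s)/2&\text{if }\Bbbk=\mathbb R,\end{cases}$$
where $s$ is the number of components of $X(\mathbb R)$. In both cases $\nu(d)=\nu(d-w)+w/|G|$.

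**Theorem 5.0.1.** *The relative integral homology of $\theta_d\colon\mathrm{Hilb}_d(X)(\Bbbk)\to\mathcal K_d(M)$ vanishes in degrees less than $\nu(d)$.*

Together with Theorem 3.0.1, this proves Theorem 2. It does not follow by applying Theorem 4.0.1 to each $U\in\mathcal D$, since the $d$ points may be spread over many balls. Instead, we use the action of zero-cycles to reduce to a statement about symmetric powers.

### 5.1 Modules over zero-cycles

Fix a field $\mathbb F$. For a finite $G$-set $S$, define
$$\Lambda(S)=\mathbb F\bigl[\mathbb N[S]^G\bigr],\qquad \Lambda^{\pm}(S)=\mathbb F\bigl[\mathbb Z[S]^G\bigr],\qquad \Phi(S)=\Lambda^\pm(S)/\Lambda(S).$$
Here $\Lambda(S)$ is a polynomial ring with one variable for each orbit, whose weight is the size of that orbit. The ring $\Lambda^\pm(S)$ is the corresponding Laurent polynomial ring. Write $\Phi_d$ for the part of $\Phi$ of weight $d$, and extend it to $G$-spaces as in Section 3.2. Proposition A.0.1 shows that
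$$\Phi_d(M)\text{ lies in degrees}\ge\nu(d)\quad\text{for all }d\in\mathbb Z.\tag{5.1.1}$$

For $U\in\mathcal D$, put $B_q(U)=H_q(\mathcal H(U);\mathbb F)$. By Lemma 4.2.1, this is a weight-graded module over $\Lambda(U)=\Lambda(\pi_0U)$, naturally in $U$.

**Lemma 5.1.2.** *Let $U\in\mathcal D$.*

1. *The comparison map induces a natural isomorphism*
$$\Lambda^\pm(U)\otimes_{\Lambda(U)}B_q(U)\cong H_q(\mathcal K(U);\mathbb F).$$
2. *The group $\mathrm{Tor}^{\Lambda(U)}_p(\mathbb F,B_q(U))$ vanishes in weight $w$ unless $p+q\ge w/|G|$.*

*Proof.* The comparison map takes the addition of a subscheme to translation by the corresponding element of $\pi_0\mathcal K(U)=\mathbb Z[\pi_0U]^G$. This gives the natural map in (1). By the Künneth theorem, both statements reduce to the case where $\pi_0U$ is a single orbit. In that case (1) is the isomorphism (4.4.1), over $\Bbbk$ or over $\mathbb C$.

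For one invariant ball, the groups $\mathrm{Tor}_0$ and $\mathrm{Tor}_1$ in weight $w\ge1$ are the cokernel and kernel of $\sigma\colon H_q(P_{w-1})\to H_q(P_w)$. The higher groups vanish. By Proposition 4.2.2, a nonzero group satisfies
$$p+q\ \ge\ \kappa\bigl(\lfloor (w-1)/2\rfloor+1\bigr)\ \ge\ \kappa w/2=w/|G|.$$
For a conjugate pair of balls we have $w=2a$, and the complex case gives $p+q\ge a=w/2$. ∎

### 5.2 Proof of Theorem 5.0.1

Both spaces have finitely generated homology groups. For the source, this holds because it is semialgebraic. The target is a finite union of components of an infinite loop space with finitely generated homotopy groups. So it suffices to prove the theorem with coefficients in an arbitrary field $\mathbb F$.

The map $\theta_d$ is the colimit of the maps $\mathcal H_d(U)\to\mathcal K_d(U)$. Filter the chains on both sides by homological truncation. Since colimits preserve connectivity, it is enough to show that
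$$\int_M C_q\ \text{ lies in degrees}\ge\nu(d)-q\quad\text{for every }q\ge0,\tag{5.2.1}$$
where $C_q(U)$ is the weight $d$ part of the cone of $B_q(U)\to H_q(\mathcal K(U);\mathbb F)$, with both groups placed in degree zero.

By Lemma 5.1.2(1) and the flatness of $\Lambda^\pm$ over $\Lambda$, the complex $C_q$ is naturally quasi-isomorphic to the weight $d$ part of the two-sided bar complex
$$\mathrm{Bar}(\Phi,\Lambda,B_q),\qquad \mathrm{Bar}_p=\Phi\otimes\Lambda^{\otimes p}\otimes B_q .$$
Filter this complex by the total weight $w\ge0$ of the factors other than $\Phi$. No face map increases $w$, so this is a natural, increasing, exhaustive filtration. Its graded pieces are
$$\Phi_{d-w}\otimes F_{q,w},\qquad\text{where } F_{q,w}=\mathrm{Bar}(\mathbb F,\Lambda,B_q)_w .$$

The functor $F_{q,w}$ is locally constant, because $\mathcal H$ is. Proposition 3.2.1(2) therefore gives
$$\int_M(\Phi_{d-w}\otimes F_{q,w})\simeq\Phi_{d-w}(M)\otimes\int_MF_{q,w}.$$
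By (5.1.1), the first factor lies in degrees $\ge\nu(d-w)$. By Lemma 5.1.2(2), the second lies in degrees $\ge w/|G|-q$. The sum of these bounds is $\nu(d)-q$, which proves (5.2.1). ∎

## 6 Computations of stable homology

In this section, Hilbert schemes stand for their spaces of complex points unless we say otherwise.

### 6.1 The stable Betti numbers

**Corollary 6.1.1.** *For $i<d$,*
$$H_i(\mathrm{Hilb}_d(X);\mathbb Z)\cong H_i\bigl(\Omega^\infty_0(ku\wedge M_+);\mathbb Z\bigr).$$
*The rank of this group is given by the formula of Corollary 3.*

*Proof.* All components of an infinite loop space are equivalent, so the first claim follows from Theorem 5.0.1. The rational homology of the identity component is the free graded-commutative algebra on the positive-degree part of
$$\pi_*(ku\wedge M_+)\otimes\mathbb Q\cong H_*(M;\mathbb Q)\otimes\mathbb Q[\beta],\qquad|\beta|=2 .$$
The Poincaré series of this algebra is the stated product. ∎

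In particular, the stable homology depends only on the stable homotopy type of $M$.

### 6.2 Some examples

**Corollary 6.2.1.** *Let $n\ge2$. In degrees less than $d$, the integral cohomology of $\mathrm{Hilb}_d(\mathbb A^n)$ is the polynomial ring on the Chern classes of the tautological bundle. In degrees less than $\lfloor d/2\rfloor$, the mod $2$ cohomology of $\mathrm{Hilb}_d(\mathbb A^n)(\mathbb R)$ is the polynomial ring on its Stiefel–Whitney classes.*

*Proof.* Apply Theorem 4.0.1. ∎

**Remark 6.2.2.** By [ES], $b_{2k}(\mathrm{Hilb}_d(\mathbb A^2))$ is the number of partitions of $k$ with at most $d-k$ parts. This is smaller than $b_{2k}(BU)$ whenever $2k>d$. So the complex range in Theorem 1 is optimal for $n=2$. For odd $d$, the same example shows that $d$ cannot be replaced by $d+1$ in Theorem 2(1).

**Corollary 6.2.3.** *For $n\ge2$, the integral homology of $\mathrm{Hilb}_d(\mathbb P^n)$ agrees in degrees less than $d$ with that of*
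$$BU\times\prod_{j=1}^nBU\langle 2j\rangle .$$

*Proof.* The projective bundle theorem gives $ku\wedge\mathbb{CP}^n_+\simeq\bigvee_{j=0}^n\Sigma^{2j}ku$. Now apply Corollary 6.1.1. ∎

For example, if $d\ge9$, the Poincaré polynomial of $\mathrm{Hilb}_d(\mathbb P^3)$ begins
$$1+2t^2+6t^4+14t^6+32t^8+\cdots .$$
The homology of $BU\langle 2j\rangle$ is torsion-free for $j\le3$, while that of $BU\langle8\rangle$ has $2$-torsion [Si, St]. Hence $\mathrm{Hilb}_d(\mathbb P^3)$ has torsion-free homology in degrees less than $d$. In contrast, for $n\ge4$ the homology of $\mathrm{Hilb}_d(\mathbb P^n)$ has $2$-torsion for all large $d$.

## Appendix A: An estimate for symmetric powers

Here we prove (5.1.1). For trivial $G$, it is the classical stable range for symmetric powers.

**Proposition A.0.1.** *For every $d\in\mathbb Z$, the complex $\Phi_d(M)$ lies in degrees $\ge\nu(d)$.*

*Proof.* Choose a finite invariant set $V\subset M$ as follows. If $M^G$ is nonempty, take one point in each of its components. Otherwise take one free orbit. Let $Y_\bullet$ be the simplicial $G$-set of singular simplices of $M$ with all vertices in $V$. For each subgroup $H\le G$, the set $V^H$ meets every component of $M^H$. So $Y_\bullet$ is $G$-equivalent to $M$.

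Therefore $\Phi_d(M)$ is the weight $d$ part of the cone of the map of simplicial commutative rings
$$\Lambda_\bullet=\mathbb F\bigl[\mathbb N[Y_\bullet]^G\bigr]\longrightarrow\Lambda^\pm_\bullet=\mathbb F\bigl[\mathbb Z[Y_\bullet]^G\bigr].$$
Let $\sigma_1,\dots,\sigma_r$ be the variables of $\Lambda_0$, one for each orbit in $V$. They occur among the polynomial generators of every $\Lambda_k$. If $r>1$, a path in $M$ between two points of $V$, added to its conjugate, shows that $\sigma_j^2=\sigma_1^2$ in $\pi_0\Lambda_\bullet$.

For a degreewise free simplicial commutative monoid, the group completion theorem [Qu] says that the homology of the group completion is obtained by inverting $\pi_0$. Here it suffices to invert $\sigma_1$, so
$$\Lambda^\pm_\bullet\simeq\Lambda_\bullet[\sigma_1^{-1}].$$
Let $a\in\{1,2\}$ be the weight of $\sigma_1$. It follows that $\Phi_d(M)$ has an exhaustive increasing filtration, whose quotients are the parts of $\Lambda_\bullet/\sigma_1$ of weights $d+a,\ d+2a,\dots$.

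To estimate these quotients, consider $\bar\Lambda=\Lambda_\bullet/(\sigma_1,\dots,\sigma_r)$. It is polynomial in each simplicial degree, and its augmentation ideal $I$ vanishes in simplicial degree zero. The $m$-th symmetric power of a connected simplicial vector space lies in degrees $\ge m$ [DP]. So $I^m/I^{m+1}=\mathrm{Sym}^m(I/I^2)$ lies in degrees $\ge m$. In weight $w$, only the terms with $w/|G|\le m\le w$ occur. Hence the weight $w$ part of $\bar\Lambda$ lies in degrees $\ge w/|G|$.

If $\Bbbk=\mathbb C$, then $r=a=1$, and we obtain the bound $d+1$. If $\Bbbk=\mathbb R$ and $s=0$, then $r=1$ and $a=2$, and we obtain the bound $(d+2)/2$.

Finally, suppose that $\Bbbk=\mathbb R$ and $s\ge1$, so that $r=s$ and $a=1$. Each $\sigma_j^2$ is zero in $\pi_0(\Lambda_\bullet/\sigma_1)$. Thus $\Lambda_\bullet/\sigma_1$ is a retract, up to homotopy, of
$$\Lambda_\bullet/(\sigma_1,\sigma_2^2,\dots,\sigma_s^2).$$
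This complex has a finite filtration whose quotients are copies of $\bar\Lambda$, with weights raised by at most $s-1$. Its weight $w$ part therefore lies in degrees $\ge(w-s+1)/2$. For $w\ge d+1$, this is at least $\nu(d)$. ∎

## References

[AF] D. Ayala and J. Francis, *Factorization homology of topological manifolds*, J. Topol. 8 (2015).

[AKS] G. Angelini-Knoll and A. Salch, *A May-type spectral sequence for higher topological Hochschild homology*, Algebr. Geom. Topol. 18 (2018).

[DP] A. Dold and D. Puppe, *Homologie nicht-additiver Funktoren. Anwendungen*, Ann. Inst. Fourier 11 (1961).

[ES] G. Ellingsrud and S. A. Strømme, *On the homology of the Hilbert scheme of points in the plane*, Invent. Math. 87 (1987).

[FF] W. Feit and N. J. Fine, *Pairs of commuting matrices over a finite field*, Duke Math. J. 27 (1960).

[Fo] J. Fogarty, *Algebraic families on an algebraic surface*, Amer. J. Math. 90 (1968).

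[GMMR] M. Graffeo, S. Monavari, R. Moschetti and A. T. Ricolfi, *The motive of the Hilbert scheme of points in all dimensions*, arXiv preprint (2024).

[Gö] L. Göttsche, *The Betti numbers of the Hilbert scheme of points on a smooth projective surface*, Math. Ann. 286 (1990).

[Ha] R. Hartshorne, *Connectedness of the Hilbert scheme*, Publ. Math. IHÉS 29 (1966).

[HA] J. Lurie, *Higher Algebra* (2017).

[HJNTY] M. Hoyois, J. Jelisiejew, D. Nardin, B. Totaro and M. Yakerson, *The Hilbert scheme of infinite affine space and algebraic K-theory*, arXiv:2002.11439.

[HKZ] A. Horev, I. Klang and F. Zou, with an appendix by J. Hahn and D. Wilson, *Equivariant nonabelian Poincaré duality and equivariant factorization homology of Thom spectra*, arXiv:2006.13348.

[Ho] G. Horrocks, *Fixed point schemes of additive group actions*, Topology 8 (1969).

[HTT] J. Lurie, *Higher Topos Theory*, Ann. of Math. Stud. 170 (2009).

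[Ia] A. Iarrobino, *Reducibility of the families of 0-dimensional schemes on a variety*, Invent. Math. 15 (1972).

[Je] J. Jelisiejew, *Pathologies on the Hilbert scheme of points*, Invent. Math. 220 (2020).

[KM] A. Kupers and J. Miller, *$E_n$-cell attachments and a local-to-global principle for homological stability*, Math. Ann. 370 (2018).

[LMS] L. G. Lewis, J. P. May and M. Steinberger, *Equivariant Stable Homotopy Theory*, Lecture Notes in Math. 1213 (1986).

[McD] D. McDuff, *Configuration spaces of positive and negative particles*, Topology 14 (1975).

[Qu] D. Quillen, *On the group completion of a simplicial monoid*, Appendix Q in E. Friedlander and B. Mazur, Mem. Amer. Math. Soc. 110 (1994), no. 529.

[Ro] M. Rosenlicht, *A remark on quotient spaces*, An. Acad. Brasil. Ci. 35 (1963).

[Sa] P. Salvatore, *Configuration spaces with summable labels*, Progr. Math. 196 (2001).

[Se] G. Segal, *K-homology theory and algebraic K-theory*, Lecture Notes in Math. 575 (1977).

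[Si] W. Singer, *Connective fiberings over BU and U*, Topology 7 (1968).

[St] R. Stong, *Determination of $H^*(BO(k,\dots,\infty),\mathbb Z_2)$ and $H^*(BU(k,\dots,\infty),\mathbb Z_2)$*, Trans. Amer. Math. Soc. 107 (1963).

[To] B. Totaro, *Torus actions, Morse homology, and the Hilbert scheme of points on affine space*, Épijournal Géom. Algébrique 5 (2021).
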